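# Sharp regularity of the Szegő projection on model and smooth worm domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Monguzzi and Peloso proved that the Szegő projection of the model worm domain $D'_\beta$ is bounded on $W^{s,p}$ for $1<p<\infty$ and $s\ge0$. We determine the exact growth of its $L^p$ norm, show that it is not of weak type $(1,1)$, and find the optimal substitute estimate. We then treat the smooth Diederich–Fornæss worm $\Omega_\beta$. Its Szegő projection is bounded on $W^s$ if and only if $|s|<\pi/(2\beta-\pi)$, and it does not preserve $C^\infty$. The method also shows that Barrett's threshold for the Bergman projection is sharp.

## 1. Introduction and statement of the main results

Fix $\beta>\frac\pi2$ and set
$$\mu=\beta-\frac\pi2,\qquad \nu=\frac{\pi}{2\mu}=\frac{\pi}{2\beta-\pi},\qquad y=\log|z_2|^2 .$$
We study the model worm and the smooth worm of Diederich and Fornæss [DF],
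$$D'_\beta=\{|\operatorname{Im}z_1-y|<\tfrac\pi2,\ |y|<\mu\},\qquad \Omega_\beta=\{|z_1-e^{iy}|^2<1-\eta(y)\}.$$
Here $\eta\ge0$ is any smooth convex function with zero set $[-\mu,\mu]$. The domain $\Omega_\beta$ is smooth, bounded and pseudoconvex. It is strongly pseudoconvex off the annulus $\mathcal A=\{z_1=0,\ |y|\le\mu\}$. Let $P$ and $S$ be the Szegő projections of $D'_\beta$ and $\Omega_\beta$, with respect to surface measure $d\sigma$ on the whole boundary.

The main theorem of Monguzzi and Peloso [MP1] says that $P$ is bounded on $W^{s,p}(bD'_\beta)$ for $1<p<\infty$ and $s\ge0$. They proved it as a step towards $\Omega_\beta$, where they expected $S$ to be unbounded on $W^s$ beyond some exponent tending to $0$ as $\beta\to\infty$. We put their theorem in sharp form, and we prove the expected statement with the exact exponent.

The map $z\mapsto(\operatorname{Im}z_1-y,\,y)$ sends $bD'_\beta$ onto the boundary of a rectangle. Let $d(z)$ be the distance from the image of $z$ to the set of vertices. Sobolev spaces on $bD'_\beta$ are taken face by face, with fractional orders defined by complex interpolation. Put $p^*=\max(p,p')$.

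**Theorem 1.** *(i) Let $\varpi$ be positive and continuous on $(0,\infty)$. The inequality*
$$\sigma\{|Pf|>\tau\}\le\frac C\tau\int_{bD'_\beta}|f|\,\varpi(d)\,d\sigma\qquad(f\in L^2,\ \tau>0)$$
*holds for some $C$ if and only if $\liminf_{d\to0}\varpi(d)/\log(1/d)>0$. In particular, $P$ is not of weak type $(1,1)$.*

*(ii) For $1<p<\infty$ and $s\ge0$, with constants independent of $p$,*
$$\|P\|_{W^{s,p}\to W^{s,p}}\le C_s(p^*)^2,\qquad \|P\|_{L^p\to L^p}\ge c\,(p^*)^2 .$$

**Theorem 2.** *Let $s\in\mathbb R$ and $1<p<\infty$.*

*(i) $S$ is bounded on $W^s(b\Omega_\beta)$ if and only if $|s|<\nu$.*

*(ii) If $S$ is bounded on $W^{s,p}(b\Omega_\beta)$, then $\big|s+\frac12-\frac1p\big|<\nu$.*

**Theorem 3.** *There is $f\in C^\infty(b\Omega_\beta)$ such that $Sf\notin W^s(b\Omega_\beta)$ for every $s>\nu$. Consequently the complex Green operator of $b\Omega_\beta$ does not preserve smooth $(0,1)$-forms.*

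Barrett [Ba] proved that the Bergman projection of $\Omega_\beta$ is unbounded on $W^s$ for $s\ge\nu$. Our method gives the converse.

**Theorem 4.** *The Bergman projection of $\Omega_\beta$ is bounded on $W^s(\Omega_\beta)$ for $0\le s<\nu$.*

We do not prove the converse of Theorem 2(ii) when $p\ne2$.

The closest earlier statement about $S$ is due to Lanzani and Stein [LS]. They announced, with an outline of a scaling argument, that for each $p\neq2$ there is a $\beta$ for which $S$ is unbounded on $L^p$. Theorem 2(ii) proves this with an explicit range. On the distinguished boundary of the other model worm, $D_\beta$, the Sobolev threshold is $\nu/2$ [MP2]; see also the survey [MP3].

For the Bergman projection, the theorem of Berndtsson and Charpentier [BC] and Liu's computation of the Diederich–Fornæss index [Li] give boundedness for $s<\pi/(4\beta)$. Sufficient conditions for estimates up to a finite order appear in [HL]. We are not aware of an earlier proof of the whole range $s<\nu$.

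Several ideas are borrowed. Section 2 refines the decomposition in [MP1] into multipliers and operators of Hilbert type. The failure of weak type is a product phenomenon, as on the bidisc [HW]. Section 3 rests on Kohn's microlocal positivity [K1] and on a twisted pairing in the spirit of [BC]. The resonance behind Proposition 4.1 is the one found by Kiselman [Ki] and Barrett [Ba]. The route to Theorem 3, through an a priori estimate obtained by the Mellin transform, is Christ's [C1]; see [C2] for a real model of the same phenomenon.

Section 2 contains the proof of Theorem 1. Boundedness of $S$ is proved in Section 3, and the negative results in Section 4. Theorem 4 and the technical lemmas are proved in Section 5.

## 2. Endpoint estimates on $D'_\beta$

### 2.1. Upper bounds

Use the coordinates $x=\operatorname{Re}z_1$, $\theta=\arg z_2$ and
$$q=(\operatorname{Im}z_1-y+\tfrac\pi2,\ y+\mu)\in\partial Q,\qquad Q=[0,\pi]\times[0,2\mu].$$
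Then $d\sigma=\omega(q)\,dq\,dx\,d\theta$ with $\omega\approx1$. Let $(\xi,j)$ be dual to $(x,\theta)\in\mathbb R\times\mathbb T$, and set $\kappa=(\xi,\xi-j/2)$. The function $e^{i\xi z_1}z_2^j$ is a constant multiple of $e^{i(\xi x+j\theta)}e^{-q\cdot\kappa}$. The description of the Hardy space in [MP1, §2] therefore reads
$$\widehat{Pf}(q;\xi,j)=\int_{\partial Q}m_{q+q'}(\kappa)\,\widehat f(q';\xi,j)\,\omega(q')\,dq',\tag{2.1}$$
where
$$m_a(\kappa)=\frac{e^{-a\cdot\kappa}}{n(\kappa)},\qquad n(\kappa)=\int_{\partial Q}e^{-2q\cdot\kappa}\omega(q)\,dq .$$
Let $n_1(\kappa_1)$ and $n_2(\kappa_2)$ be the contributions to $n$ of the sides $q_2=0$ and $q_1=0$, respectively.

**Lemma 2.1.** *We have $m_{q+q'}=b_0+1_{\{\kappa_1>0\}}b_1+1_{\{\kappa_2>0\}}b_2$, where each $b_i$ is the Fourier transform of a measure on $\mathbb R^2$ of norm at most $C/(d(q)+d(q'))$.*

The proof is in Section 5. Pushing these measures forward to $\mathbb R\times\mathbb T$, we obtain $P=B_0+\Pi_1B_1+\Pi_2B_2$, where for $1\le p<\infty$
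$$\|B_if(q,\cdot)\|_{L^p(\mathbb R\times\mathbb T)}\le C\int_{\partial Q}\frac{\|f(q',\cdot)\|_{L^p(\mathbb R\times\mathbb T)}}{d(q)+d(q')}\,dq' .$$
Here $\Pi_1$ is the Riesz projection in $x$, and $\Pi_2$ is its conjugate by the shear $(x,\theta)\mapsto(x,\theta-x/2)$. Both are of weak type $(1,1)$ and have $L^p$ norm $O(p^*)$.

Integration in $q$ gives $\|B_if\|_1\le C\int|f|\log(2+1/d)\,d\sigma$. This proves sufficiency in Theorem 1(i).

Hilbert's inequality gives $\|B_i\|_{L^p\to L^p}\le Cp^*$, so $\|P\|_{L^p\to L^p}\le C(p^*)^2$. By (2.1), each $q$-derivative of $Pf$ is a constant linear combination of $P\partial_xf$ and $P\partial_\theta f$. The Sobolev bound follows for integer $s$, and then for all $s\geq0$ by interpolation.

### 2.2. Lower bounds

Put $x_1=x+2\theta$ and $x_2=-2\theta$, so that $\xi x+j\theta=\kappa_1x_1+\kappa_2x_2$. The face $q_1=0$ is parametrized by $|x_1|<2\pi$, $x_2\in\mathbb R$, $0<q_2<2\mu$. For test functions $g,F$ and large $R$, let $f_R=g(Rx_1)F(x_2,q_2)$ on this face and $f_R=0$ elsewhere.

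For $0\le a_2\le4\mu$ we have
$$0\le m_{(0,a_2)}(\kappa)\le e^{-a_2\kappa_2}/n_2(\kappa_2)\le C\langle\kappa_2\rangle .$$
Moreover $m_{(0,a_2)}$ tends to $e^{-a_2\kappa_2}/n_2(\kappa_2)$ as $\kappa_1\to+\infty$, and to $0$ as $\kappa_1\to-\infty$. In the inversion formula for (2.1), the sum over $j$ is a Riemann sum in $\kappa_1/R$. Dominated convergence gives the pointwise limit
$$Pf_R(x_1/R,x_2,q_2)\to\Pi g(x_1)\,\mathcal BF(x_2,q_2),$$
where $\Pi$ is the Riesz projection and
$$\widehat{\mathcal BF}(\kappa_2,q_2)=\int_0^{2\mu}\frac{e^{-(q_2+q_2')\kappa_2}}{n_2(\kappa_2)}\widehat F(\kappa_2,q_2')\,\omega(0,q_2')\,dq_2'.$$
By Fatou's lemma, the estimates in Theorem 1 pass from $P$ to $\Pi\otimes\mathcal B$.

Let $F\ge0$ have integral $1$ and be supported in $(-\varepsilon,\varepsilon)\times(\varepsilon,2\varepsilon)$. If $\varepsilon\le q_2\le\mu$ and $\frac12\le q_2\kappa_2\le1$, then $\operatorname{Re}\widehat{\mathcal BF}\ge c/q_2$. The Hausdorff–Young inequality gives $\|\mathcal BF(\cdot,q_2)\|_p\ge c/q_2$, uniformly for $1\le p\le2$. By Hölder's inequality in $q_2$,
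$$\|\mathcal BF\|_p\ge c\log(\mu/\varepsilon).\tag{2.2}$$

Choose $\varepsilon=\mu e^{-p'}$ and $F\le C\varepsilon^{-2}$, so that $\|F\|_p\le C$. Since $\|\Pi\|_{L^p\to L^p}\ge cp'$, we obtain $\|P\|_{L^p\to L^p}\ge c(p')^2$ for $p\le2$. Duality covers $p\ge2$.

Finally, assume the inequality in (i), and let $g$ run through an approximate identity. Then $|\Pi g(x_1)|\to1/(2\pi|x_1|)$, and the weak-type inequality becomes $\|\mathcal BF\|_1\le C\int F\,\varpi(q_2)$. Concentrating $F$ at $(0,3\varepsilon/2)$ and using (2.2) gives $\varpi(3\varepsilon/2)\ge c\log(\mu/\varepsilon)$. This proves Theorem 1. ∎

## 3. Sobolev boundedness of the Szegő projection on $\Omega_\beta$

### 3.1. Coordinates near the annulus

Write $M=b\Omega_\beta$. Let $\|\cdot\|_{s,p}$ be the norm of $W^{s,p}(M)$, and $\|\cdot\|_s=\|\cdot\|_{s,2}$. Put $r=\sqrt{1-\eta}$ and fix $\delta_0>0$ such that $r>0$ for $|y|\le\mu+\delta_0$. On $\mathcal N=M\cap\{|y|<\mu+\delta_0\}$ use the coordinates
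$$z_1=e^{iy}(1-r(y)e^{it}),\qquad z_2=e^{y/2+i\theta},\qquad t,\theta\in\mathbb T .$$
Then $\mathcal A=\{t=0,\ |y|\le\mu\}$. For small $\delta$ let $U_\delta=\{|t|<\delta,\ |y|<\mu+\delta\}$.

The fibres $z_2=\text{const}$ of $\Omega_\beta$ are discs. Hence elements of $H^2(M)$ have only nonnegative frequencies in $t$. The tangential Cauchy–Riemann field, which annihilates $z_1$ and $z_2$, is
$$\bar L=\partial_y+\tfrac i2\partial_\theta+b\,\partial_t,\qquad b=b_1+ib_2=\frac{e^{-it}+ir'}{r}-1 .$$
We have $d\sigma=\varrho(y,t)\,dy\,dt\,d\theta$. The three coordinate vectors are orthogonal along $\mathcal A$, and $\varrho=e^y/2$ there. Thus
$$b=0,\qquad \partial_tb=-i,\qquad \bar L\log\varrho=1\qquad\text{on }\mathcal A.\tag{3.1}$$

From now on $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(dy\,dt\,d\theta)$. We put $D_t=-i\partial_t$ and $\|u\|_{(s)}=\|\langle D_t\rangle^su\|$. For $\gamma\in\mathbb R$ define the skew-adjoint operators
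$$X_\gamma=\partial_y+b_1\partial_t+\tfrac12(\partial_tb_1)+\tfrac i2+i\gamma,\qquad Y=\tfrac12\partial_\theta+b_2\partial_t+\tfrac12(\partial_tb_2)+\tfrac i2 .$$
Set $T_\gamma=-X_\gamma+iY$ and $T=T_0$, so that $T_\gamma=T-i\gamma$. Let $\bar L^*$ be the formal adjoint of $\bar L$ with respect to $d\sigma$. By (3.1),
$$\varrho^{1/2}\bar L\varrho^{-1/2}=T^*+e,\qquad \varrho^{1/2}\bar L^*\varrho^{-1/2}=T+\bar e,\tag{3.2}$$
where $e(y,t)$ is smooth and vanishes on $\mathcal A$.

The following three lemmas are proved in Section 5. Constants $C$ are independent of $\delta$ and $\varepsilon$. Constants $C_\delta$ may depend on $\delta$ but not on $\varepsilon$.

**Lemma 3.1.** *Let $s>-1$, $s'=\max(s,0)-1$ and $1<p<\infty$. Let $u\in W^{-1}(M)$ be supported in a fixed compact subset of $\mathcal N$. Then each of $\|u\|_{s,p}$ and $\|\langle D_t\rangle^su\|_{L^p}$ is at most $C$ times the other plus $C(\|\bar Lu\|_{s',p}+\|u\|_{-1})$.*

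**Lemma 3.2.** *Let $w\in L^2$ be supported in $|y|\le\mu+\delta$ and have only positive frequencies in $t$. Suppose $Tw\in L^2$. Then, for $\gamma\in\mathbb R$,*
$$\big(\|X_\gamma w\|^2+\|Yw\|^2\big)^{1/2}\le\|T_\gamma w\|+C\|w\|_{(-1/2)},\qquad \frac{\pi}{2(\mu+\delta)}\|w\|\le\|X_\gamma w\|,$$
*and $\|w(y,\cdot)\|_{L^2(\mathbb T^2)}\le\delta^{1/2}\|X_\gamma w\|$ for $|y|\ge\mu$.*

For $s>0$, $\gamma\ge0$ and $0\le\varepsilon\le1$, let $\Lambda$ and $\varsigma$ be the Fourier multipliers in $t$ that vanish for $k\le0$ and are given for $k\ge1$ by
$$\Lambda(k)=\frac{k^{\gamma+s}}{(1+\varepsilon k)^{s}},\qquad \varsigma(k)=\frac{s}{1+\varepsilon k}\in[0,s].$$

**Lemma 3.3.** *For smooth $c(y,t)$,*
$$\|[\Lambda,c]u\|+\big\|[\Lambda,c\,\partial_t]u-(\partial_tc)(\gamma+\varsigma)\Lambda u\big\|\le C\big(\|\Lambda u\|_{(-1)}+\|u\|\big).$$
*If $u$ is supported in $|t|\le\delta$, then $\Lambda u$ and $\varsigma\Lambda u$ have $L^2$ norm at most $C_\delta\|u\|$ on $|t|\ge2\delta$.*

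### 3.2. A first order system

Both projections will lead to a system
$$(T^*+2i\gamma+e_1)H=F_1,\qquad (T+e_2)V+H=F_2.\tag{3.3}$$
Here $H$ and $V$ are supported in $U_\delta$, and $e_1,e_2$ are fixed smooth functions of $(y,t)$ vanishing on $\mathcal A$. The Szegő projection has $\gamma=0$, and the Bergman projection has $\gamma=\frac12$. Put
$$\mathcal M=\|H\|_{(\gamma)}+\|V\|_{(\gamma)}+\|F_1\|_{(s+\gamma)}+\|F_2\|_{(s+\gamma)} .$$

**Proposition 3.4.** *Let $0<s<\nu$ and let $\delta$ be small enough. If (3.3) holds and $\mathcal M<\infty$, then $\|\Pi_+H\|_{(s+\gamma)}\le C_\delta\mathcal M$, where $\Pi_+$ is the projection onto positive frequencies in $t$.*

*Proof.* For the moment let $s>0$ be arbitrary. Put $g=\Lambda H$ and $w=\Lambda V$, and assume that $g,w\in L^2$. This is automatic when $\varepsilon>0$. Splitting frequencies at $k=\delta^{-2}$ gives
$$\|w\|_{(-1/2)}\le\delta\|w\|+C_\delta\mathcal M,\qquad \|g\|_{(-1/2)}\le\delta\|g\|+C_\delta\mathcal M.\tag{3.4}$$

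Apply $\Lambda$ to (3.3). The $t$-derivative terms of $T^*$ and $T$ are $b\,\partial_t$ and $-\bar b\,\partial_t$. The functions $e_1$, $e_2$ and $\partial_tb+i$ are $O(\delta)$ on $U_{2\delta}$. Lemma 3.3 and (3.4) therefore yield
$$(T_\gamma^*-i\varsigma)g=E_1,\qquad (T_\gamma-i\varsigma)w+g=E_2,\tag{3.5}$$
$$\mathcal E:=\|E_1\|+\|E_2\|\le C\delta(\|g\|+\|w\|)+C_\delta\mathcal M.\tag{3.6}$$

Pair the first equation with $w$ and integrate by parts, which Friedrichs' lemma permits. Eliminating $g$ by the second equation gives
$$\langle(T_\gamma-i\varsigma)w,(T_\gamma+i\varsigma)w\rangle=\langle E_2,(T_\gamma+i\varsigma)w\rangle-\langle E_1,w\rangle .$$
The real part of the left side is $\|T_\gamma w\|^2-\|\varsigma w\|^2$. Hence
$$\|T_\gamma w\|^2-s^2\|w\|^2\le\mathcal E\big(\|T_\gamma w\|+(s+1)\|w\|\big),$$
and so $\|T_\gamma w\|\le s\|w\|+C\mathcal E$. By (3.5), also $\|g\|\le2s\|w\|+C\mathcal E$. Inserting this in (3.6), we find for small $\delta$
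$$\mathcal E\le C\delta\|w\|+C_\delta\mathcal M,\qquad \|T_\gamma w\|\le(s+C\delta)\|w\|+C_\delta\mathcal M,\qquad \|g\|\le C\|w\|+C_\delta\mathcal M.\tag{3.7}$$

Lemma 3.2 and (3.4) now give
$$\frac{\pi}{2(\mu+\delta)}\|w\|\le(s+C\delta)\|w\|+C_\delta\mathcal M .$$
If $s<\nu$ and $\delta$ is small, the first term on the right is absorbed. Then $\|g\|\le C_\delta\mathcal M$ for all $\varepsilon>0$, and we let $\varepsilon\to0$. ∎

### 3.3. Boundedness of $S$ for $|s|<\nu$

Define a global field $\bar L_0$ on $M$ by $du\wedge dz_1\wedge dz_2=(\bar L_0u)\,d\sigma$. It spans $T^{0,1}M$, and its kernel in $L^2$ is $H^2(M)$. Stokes' theorem gives $\bar L_0^*=-L_0$.

We use two known results. First, $\bar L_0$ has closed range in $L^2(M)$ [BS, K2]. Second, let $\zeta,\zeta'$ be cutoffs supported in the strongly pseudoconvex part of $M$, with $\zeta'=1$ near $\operatorname{supp}\zeta$. Then for $s\ge0$, by [K1],
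$$\|\zeta Sf\|_s\le C(\|\zeta'f\|_s+\|f\|_0),\qquad \|\zeta u\|_s\le C(\|\zeta'\bar L_0u\|_s+\|\bar L_0u\|_0)\quad\text{if }u\perp H^2(M).$$

Let $s>0$, $f\in W^s(M)$ and $h=Sf$. By closed range, $f-h=\bar L_0^*v_0$ with $\bar v_0\perp H^2(M)$ and $\|v_0\|_0\le C\|f\|_0$. The two estimates above, applied to $f$ and $\bar v_0$, give
$$\|\zeta h\|_s+\|\zeta v_0\|_s\le C_\zeta\|f\|_s\qquad\text{whenever }\zeta=0\text{ near }\mathcal A.\tag{3.8}$$

On $\mathcal N$ we have $\bar L_0=c\bar L$ with $c$ smooth, so $f-h=\bar L^*v$ with $v=\bar cv_0$. Choose $\chi(y,t)\in C_c^\infty(U_\delta)$ equal to $1$ near $\mathcal A$, and put
$$H=\chi\varrho^{1/2}h,\qquad V=\chi\varrho^{1/2}v .$$
By (3.2), these satisfy (3.3) with $\gamma=0$ and
$$F_1=\varrho^{1/2}(\bar L\chi)h,\qquad F_2=\varrho^{1/2}\big(\chi f-(L\chi)v\big).$$
By (3.8), $\mathcal M\le C_\delta\|f\|_s$.

Since $h$ has no negative frequencies and $\chi\varrho^{1/2}$ is smooth, $\|H-\Pi_+H\|_{(s)}\le C_\delta\|f\|_0$. Lemma 3.1 applied to $\chi h$, together with (3.8), now gives
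$$\|h\|_s\le C_\delta\big(\|\Pi_+H\|_{(s)}+\|f\|_s\big).\tag{3.9}$$
For $0<s<\nu$, Proposition 3.4 shows that $S$ is bounded on $W^s$. Negative $s$ follows by duality. ∎

## 4. Irregularity of the Szegő projection on $\Omega_\beta$

### 4.1. Unboundedness on the critical line

**Proposition 4.1.** *Let $1<p<\infty$ and $s+\frac12-\frac1p=\nu$. The ratio $\|Sf\|_{s,p}/\|f\|_{s,p}$ is unbounded as $f$ ranges over the nonzero functions in $L^2\cap W^{s,p}$ that are independent of $\theta$.*

*Proof.* On $\overline{\Omega}_\beta\setminus\mathcal A$ we have $\operatorname{Re}(z_1e^{-iy})>0$. So $iy+\operatorname{Log}(z_1e^{-iy})$ is a holomorphic branch of $\log z_1$. For small $\varepsilon>0$ set
$$h_\varepsilon=z_1^a,\qquad a=\nu-\tfrac12+\tfrac i2+\varepsilon .$$
Since $\nu>0$, these functions are bounded in $H^2$. Off $\mathcal A$ they are smooth, uniformly in $\varepsilon$.

*The size of $h_\varepsilon$.* On $\mathcal N$ we have $h_\varepsilon=e^{iay}(1-re^{it})^a$. The $k$-th Taylor coefficient of $(1-\zeta)^a$ is $k^{-a-1}(1+O(1/k))/\Gamma(-a)$, and $\operatorname{Re}(a-s)=\varepsilon-\frac1p$. Comparing coefficients, we obtain, uniformly on $\mathcal N$,
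$$\langle D_t\rangle^sh_\varepsilon=\frac{\Gamma(s-a)}{\Gamma(-a)}\,e^{iay}(1-re^{it})^{a-s}+O(1),\qquad \langle D_t\rangle^{s-1}h_\varepsilon=O(1).\tag{4.1}$$
The Gamma factor has a finite nonzero limit as $\varepsilon\to0$, because $\operatorname{Im}a=\frac12$. The $p$-th power of the modulus of the main term is at most $C|t|^{p\varepsilon-1}$, and is comparable to $|t|^{p\varepsilon-1}$ when $|y|\le\mu$.

Lemma 3.1, with a fixed cutoff in $y$, gives $\|h_\varepsilon\|_{s,p}\approx\varepsilon^{-1/p}$. Since $s'<s$ and $h_\varepsilon$ is bounded in $L^2$, compactness of the Sobolev embedding gives
$$\|h_\varepsilon\|_{s',p}=o(\varepsilon^{-1/p}).\tag{4.2}$$

*A small preimage.* For $\phi(y)\in C_c^\infty(-\mu,\mu)$ put $f_\varepsilon=h_\varepsilon-\bar L^*(\phi h_\varepsilon)$. On $|y|<\mu$ we have $Lh_\varepsilon=ia(1+e^{it})h_\varepsilon$ in the sense of distributions. Also $\bar L^*=-L-\operatorname{div}L$, where $\operatorname{div}L=L\log\varrho+\partial_t\bar b$ equals $1+i$ on $\mathcal A$. Thus
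$$f_\varepsilon=G_\varepsilon h_\varepsilon,\qquad G_\varepsilon=1+\phi'+\big(ia(1+e^{it})+\operatorname{div}L\big)\phi\in C^\infty(M).$$
In particular $\bar L^*(\phi h_\varepsilon)\in L^2$. By Friedrichs' lemma it is orthogonal to $H^2(M)$, so $Sf_\varepsilon=h_\varepsilon$.

At $t=\varepsilon=0$ the function $G_\varepsilon$ equals $1+\phi'+2i\nu\phi$. This expression vanishes for
$$\phi_0(y)=\frac{i}{2\nu}\big(1+e^{-2i\nu y}\big),$$
and $\phi_0(\pm\mu)=0$ because $2\nu\mu=\pi$. Take $\phi=\chi_0\phi_0$, where $\chi_0\in C_c^\infty(-\mu,\mu)$ equals $1$ on $|y|\le\mu-\delta$ and $|\chi_0'|\le C/\delta$. Then $1+\phi'+2i\nu\phi=1-\chi_0+\chi_0'\phi_0$, so
$$|G_\varepsilon|\le C\,1_{\{|y|>\mu-\delta\}}+C(|t|+\varepsilon).$$

Let $\chi(y)$ equal $1$ on $|y|\le\mu+\delta$ and vanish for $|y|\ge\mu+2\delta$, with $0\le\chi\le1$. For fixed $\delta$, the functions $(1-\chi)f_\varepsilon$ are bounded in $C^\infty$. Apply Lemma 3.1 to $\chi f_\varepsilon$. The term $\bar L(\chi f_\varepsilon)=\bar L(\chi G_\varepsilon)h_\varepsilon$ is controlled by (4.2). The commutator $[\langle D_t\rangle^s,G_\varepsilon]$ has order $s-1$ in $t$, so it is controlled by (4.1). Therefore
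$$\|f_\varepsilon\|_{s,p}\le C\|\chi G_\varepsilon\langle D_t\rangle^sh_\varepsilon\|_{L^p}+o(\varepsilon^{-1/p})\le\big(C\delta^{1/p}+o(1)\big)\varepsilon^{-1/p}.$$
Let $\varepsilon\to0$ and then $\delta\to0$. ∎

*Proof of Theorem 2.* Suppose that $S$ is bounded on $W^{s,p}$ and $|s+\frac12-\frac1p|\ge\nu$. By duality we may assume $s+\frac12-\frac1p\ge\nu$. By interpolation with $L^2$ we may assume equality, which contradicts Proposition 4.1. This proves (ii). Together with §3.3 it proves (i). ∎

### 4.2. An a priori estimate above the threshold

**Proposition 4.2.** *Let $\nu<s<2\nu$. If $f\in W^s(M)$ is independent of $\theta$ and $Sf\in W^s(M)$, then $\|Sf\|_s\le C\|f\|_s$.*

*Proof.* Take $H,V$ from §3.3 and $g,w$ from §3.2, with $\gamma=0$. The function $h$ is independent of $\theta$. After averaging, so is $v$.

*Step 1: removal of the regularization.* Since $h\in W^s$, the norm $\|g\|$ is bounded uniformly in $\varepsilon$. By (3.5),
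$$T_{s/2}w=E_2-g+i(\varsigma-\tfrac s2)w,\qquad |\varsigma-\tfrac s2|\le\tfrac s2<\nu .$$
For small $\delta$, Lemma 3.2 (with parameter $s/2$), (3.4) and (3.6) show that $\|w\|$ is also bounded uniformly in $\varepsilon$. Hence $g,w\in L^2$ when $\varepsilon=0$. From now on $\varepsilon=0$, so $\varsigma=s$ on positive frequencies, and (3.5)–(3.7) hold.

Call a quantity *negligible* if it is at most $C\delta^{1/2}\|w\|+C_\delta\|f\|_s$. By (3.7) and Lemma 3.2,
$$\|g\|+\|X_0w\|+\|Yw\|\le C\|w\|+C_\delta\|f\|_s.\tag{4.3}$$
Thus $\mathcal E$, the norm of $w$ on $|y|>\mu$, and the norms of the traces $w(\pm\mu,\cdot)$ are negligible. By Lemma 3.3, so are the norms of $g$ and $w$ on $|t|\ge2\delta$.

*Step 2: the model system.* Put $Z=-i(t\partial_t+\frac12)-\frac12-is$. For $|y|<\mu$ we have $b=-it+O(t^2)$. On functions independent of $\theta$, for $|t|<1$, it follows that
$$T^*-is=(\partial_y+\tfrac i2)+Z+Z\alpha_1+\alpha_2,\qquad T-is=-(\partial_y+\tfrac i2)+Z+\alpha_3Y+\alpha_4 ,$$
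where the $\alpha_j$ are multiplications by smooth functions that are $O(|t|)$.

Let $\chi_1(t)$ equal $1$ on $|t|\le2\delta$ and vanish for $|t|\ge3\delta$. Regard $\tilde g=e^{iy/2}\chi_1g$ and $\tilde w=e^{iy/2}\chi_1w$ as functions on $(-\mu,\mu)\times\mathbb R$. By (3.5) and (4.3),
$$(\partial_y+Z)\tilde g=R_1+ZR_2,\qquad(-\partial_y+Z)\tilde w+\tilde g=R_3,$$
where $R_1,R_2,R_3$ have negligible $L^2$ norms.

*Step 3: solution of the model system.* The unitary Mellin transform on each half-line $\pm t>0$ turns $Z$ into multiplication by $\zeta\in\mathbb R-is$. Keeping the same names for the transforms and eliminating $\tilde g$, we get
$$(\zeta^2-\partial_y^2)\tilde w=(\partial_y+\zeta)R_3-R_1-\zeta R_2 .$$
For almost every $\zeta$ we have $\tilde w(\cdot,\zeta)\in W^1(-\mu,\mu)$. Test the equation with $\varphi_k=\sin k\nu(y+\mu)$, $k\ge1$, which vanishes at $\pm\mu$:
$$(\zeta^2+k^2\nu^2)\int\tilde w\varphi_k\,dy=\int(\zeta R_3-R_1-\zeta R_2)\varphi_k\,dy-\int R_3\varphi_k'\,dy-\big[\tilde w\varphi_k'\big]_{-\mu}^{\mu}.$$
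Since $s\notin\nu\mathbb Z$, we have $|\zeta^2+k^2\nu^2|=|\zeta+ik\nu||\zeta-ik\nu|\ge c(|\zeta|+k)^2$. Therefore
$$\Big|\int\tilde w\varphi_k\Big|\le C\Big(\sum_j\Big|\int R_j\varphi_k\Big|+\Big|\int R_3\frac{\varphi_k'}{k}\Big|+\frac1k\sum_\pm|\tilde w(\pm\mu,\zeta)|\Big).$$

Square, sum in $k$ by Bessel's inequality, and integrate in $\zeta$. This shows that $\|\tilde w\|$ is negligible. By Step 1, so is $\|w\|$. For small $\delta$ we conclude that $\|w\|\le C_\delta\|f\|_s$. The proposition follows from (4.3) and (3.9). ∎

*Proof of Theorem 3.* Let $\nu<s<2\nu$ and suppose that $S(C^\infty)\subset W^s$. Let $\mathrm{Av}$ denote averaging in $\theta$. By Proposition 4.2 and density, $S\,\mathrm{Av}$ is bounded on $W^s$. By interpolation it is bounded on $W^\nu$, contradicting Proposition 4.1.

Hence $\{f\in C^\infty(M):Sf\in W^s\}$ is a proper subspace of the Fréchet space $C^\infty(M)$. It is the union of the closed sets $\{\|Sf\|_s\le k\}$, $k\in\mathbb N$, so it is meagre. Baire's theorem, applied to a sequence $s\downarrow\nu$, gives the required $f$.

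If the complex Green operator $\mathbf G$ preserved smooth forms, then $S=I-\bar\partial_b^*\mathbf G\bar\partial_b$ would preserve smooth functions. This proves the last assertion. ∎

## 5. Proofs of Theorem 4 and Lemmas 2.1, 3.1–3.3

### 5.1. Proof of Theorem 4

Write $\Omega=\Omega_\beta$. Let $0<s<\nu$ and $f\in W^s(\Omega)$, and let $h$ be the Bergman projection of $f$. Then $f-h=\bar\partial^*\alpha$, where $\alpha=N_1\bar\partial f=\alpha_1d\bar z_1+\alpha_2d\bar z_2$ and $N_1$ is the $\bar\partial$-Neumann operator.

The map $f\mapsto\alpha$ is bounded on $L^2$. Kohn's local regularity at strongly pseudoconvex points (see [St, Chapters 2 and 3]) gives, for $\zeta\in C^\infty(\overline\Omega)$ vanishing near $\mathcal A$,
$$\|\zeta h\|_{W^s(\Omega)}+\|\zeta\alpha\|_{W^s(\Omega)}+\|\zeta h|_M\|_{s-1/2}\le C_\zeta\|f\|_{W^s(\Omega)}.\tag{5.1}$$
Here one interpolates between integer orders. We also use the standard equivalence $\|h\|_{W^s(\Omega)}\approx\|h|_M\|_{s-1/2}$ for harmonic $h$ and $s\ge0$.

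Parametrize the fibres over $\mathcal N$ by $z_1=e^{iy}(1-r\omega)$, $|\omega|<1$. For $u\in L^2(\Omega)$ define
$$\mathcal Ku(y,t,\theta)=\frac1\pi\int_{|\omega|<1}\frac{u(z_1,z_2)}{1-\bar\omega e^{it}}\,dA(\omega).$$
Bessel's inequality gives $\|\mathcal Ku\|_{(1/2)}\le C\|u\|_{L^2(\Omega)}$. Since $\mathcal K$ commutes with rotations of $\omega$, interpolation gives $\|\mathcal Ku\|_{(s+1/2)}\le C\|u\|_{W^s(\Omega)}$.

Put $\tilde h=\mathcal Kh$ and $v=\mathcal K(\alpha_2/z_2)$. The kernel of $\mathcal K$ is smooth away from $\omega=e^{it}$. So (5.1) bounds $\tilde h$ and $v$ in $\|\cdot\|_{(s+1/2)}$ away from $\mathcal A$.

Let $\phi\in C_c^\infty(\mathcal N)$ have nonnegative frequencies in $t$, and let $\Phi$ be its extension holomorphic in $z_1$. Then
$$\int_\Omega u\overline\Phi\,dV=\int\mathcal Ku\;\overline\phi\;\tilde\varrho\,dy\,dt\,d\theta,\qquad \tilde\varrho=\tfrac14r^2e^y .$$
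The function $\bar z_2\partial_{\bar z_2}\Phi$ is holomorphic in $z_1$ and has boundary values $\bar L\phi$. Testing $f-h=\bar\partial^*\alpha$ against $\Phi$ therefore gives
$$\bar L^*v+\tilde h=\mathcal Kf,$$
with the adjoint now taken for the density $\tilde\varrho$. This test suffices because both sides have only nonnegative frequencies.

If $h=\sum h_k(y,\theta)\omega^k$, then $\tilde h=\sum h_ke^{ikt}/(k+1)$. Comparing Fourier coefficients with those of $\bar Lh=0$ gives
$$\Big(\bar L+\frac{ie^{-it}}{r}\Big)\tilde h=\frac{ie^{-it}}{r}\,h_0 .$$
The right side is smooth in $t$, and $ie^{-it}/r=i$ on $\mathcal A$. Moreover $\tilde\varrho$ satisfies (3.1), hence (3.2).

With $\chi$ as in §3.3, the functions $H=\chi\tilde\varrho^{1/2}\tilde h$ and $V=\chi\tilde\varrho^{1/2}v$ thus solve (3.3) with $\gamma=\frac12$ and $\mathcal M\le C_\delta\|f\|_{W^s(\Omega)}$. Proposition 3.4 bounds $\|\Pi_+H\|_{(s+1/2)}$. The remaining frequencies of $H$ are bounded as in §3.3.

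Since $h|_M=(D_t+1)\tilde h$, we obtain $\|\chi h|_M\|_{(s-1/2)}\le C\|f\|_{W^s(\Omega)}$. Lemma 3.1 and (5.1) give $\|h|_M\|_{s-1/2}\le C\|f\|_{W^s(\Omega)}$, which is the desired estimate. ∎

### 5.2. Proof of Lemma 2.1

Choose smooth $\chi_\pm$ with $\chi_++\chi_-=1$ and $\operatorname{supp}\chi_\pm\subset\{\pm\kappa\ge-1\}$. By the reflections of $Q$, it suffices to treat $\chi_+(\kappa_1)\chi_+(\kappa_2)m_a$ with $a=q+q'$. Assume $a_1\ge a_2$, the other case being symmetric. Then $2a_1\ge d(q)+d(q')$.

For $\kappa_1,\kappa_2\ge-1$, integration over the four sides gives
$$n_1\approx\langle\kappa_1\rangle^{-1},\qquad n\approx\langle\kappa_1\rangle^{-1}+\langle\kappa_2\rangle^{-1},\qquad n-n_1=O(\langle\kappa_2\rangle^{-1}).$$
Each derivative in $\kappa_i$ improves the upper bounds by a factor $\langle\kappa_i\rangle^{-1}$.

Let $\phi$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\phi_k=\phi(2^{-k}\cdot)$, $\psi_0=\chi_+-\phi_0$ and $\psi_k=\phi_{k-1}-\phi_k$ for $k\geq1$. The function under study equals
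$$\sum_{k\ge0}\frac{\psi_k(\kappa_1)e^{-a_1\kappa_1}}{n_1(\kappa_1)}\,\phi_k(\kappa_2)e^{-a_2\kappa_2}+\sum_{k,l\ge0}\psi_k(\kappa_1)\psi_l(\kappa_2)e^{-a\cdot\kappa}\Big(\frac1n-\frac{1_{\{l>k\}}}{n_1}\Big).$$

After rescaling its support to unit size, the $(k,l)$ term has all derivatives $O(2^{k-|k-l|}e^{-ca_12^k})$. Its inverse Fourier transform has $L^1$ norm of the same order.

In the first sum, write
$$\phi_k(\kappa_2)e^{-a_2\kappa_2}=1_{\{\kappa_2>0\}}\,\phi_k(|\kappa_2|)\,e^{-a_2|\kappa_2|}.$$
The last two factors are Fourier transforms of measures with uniformly bounded norms. The factor in $\kappa_1$ contributes $O(2^ke^{-ca_12^k})$. The lemma follows from $\sum_k2^ke^{-ca_12^k}\le C/a_1$. ∎

### 5.3. Proof of Lemma 3.1

Let $\xi=(\xi_y,\xi_t,\xi_\theta)$ be the dual variables. Where $\xi_t=0$, the symbol of $\bar L$ is $i\xi_y-\xi_\theta/2$. So $\bar L$ is elliptic on a cone $|\xi_t|\le2c|\xi|$.

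Let $\Psi$ be a Fourier multiplier of order zero, supported in this cone and equal to $1$ for $|\xi_t|\le c|\xi|$, $|\xi|\ge1$. Microlocal ellipticity gives
$$\|\Psi u\|_{s'+1,p}\le C(\|\bar Lu\|_{s',p}+\|u\|_{-1}).$$
Since $s'+1=\max(s,0)$, this controls both norms of $\Psi u$. On the support of $1-\Psi$ we have $\langle\xi_t\rangle\approx\langle\xi\rangle$. By Mikhlin's theorem, each of the two norms of $(1-\Psi)u$ is bounded by either norm of $u$. ∎

### 5.4. Proof of Lemma 3.2

Mollification preserves positivity of the frequencies. By Friedrichs' lemma we may therefore assume that $w$ is smooth. Direct calculation, using $r^2=1-\eta$, gives
$$i[X_\gamma,Y]=\tfrac12(\lambda D_t+D_t\lambda),\qquad \lambda=\frac{\eta''+\eta+(\cos t-r)^2+(\sin t-2r')^2}{2r^2}\ge0 .$$
Hence
$$\|T_\gamma w\|^2=\|X_\gamma w\|^2+\|Yw\|^2+\operatorname{Re}\langle\lambda D_tw,w\rangle .$$
Let $J=D_t^{1/2}\Pi_+$. The last term equals
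$$\langle\lambda Jw,Jw\rangle+\tfrac12\langle[[\lambda,J],J]w,w\rangle .$$
The first summand is nonnegative, and the double commutator has order $-1$ in $t$. This proves the first inequality.

Now put $\rho(y)=\|w(y,\cdot)\|_{L^2(\mathbb T^2)}$. Since $X_\gamma-\partial_y$ is skew-adjoint on each torus, $|\rho'(y)|\le\|X_\gamma w(y,\cdot)\|_{L^2(\mathbb T^2)}$ almost everywhere. Also $\rho$ vanishes at $\pm(\mu+\delta)$. Wirtinger's inequality gives the second assertion, and the Cauchy–Schwarz inequality gives the third. ∎

### 5.5. Proof of Lemma 3.3

For real $k\ge1$, uniformly in $\varepsilon$,
$$k\Lambda'(k)=(\gamma+\varsigma(k))\Lambda(k),\qquad|\Lambda^{(n)}(k)|\le C_nk^{-n}\Lambda(k),\qquad\Lambda(k)\le k^{\gamma+s}.$$
In the Fourier basis, the two operators in the lemma have $(k,l)$ entries
$$\hat c(k-l)\big(\Lambda(k)-\Lambda(l)\big)\qquad\text{and}\qquad il\,\hat c(k-l)\big(\Lambda(k)-\Lambda(l)-(k-l)\Lambda'(l)\big),$$
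where $\Lambda'(l)=0$ for $l\le0$.

If $l\ge2$ and $|k-l|\le l/2$, Taylor's formula bounds both entries by $C\langle k-l\rangle^{-2}\Lambda(l)/l$. All other entries decrease rapidly in $|k|+|l|$. Schur's test gives the inequality.

Repeated summation by parts shows that the convolution kernels of $\Lambda$ and $\varsigma\Lambda$ are bounded on $|t|\ge\delta$, uniformly in $\varepsilon$. This proves the last assertion. ∎
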